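\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{OP}[theorem]{Open Problem}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Row}{Row}
\DeclareMathOperator{\Col}{Col}

\begin{document}

\title[Mixing time of the CDG process up to a bounded error]{The mixing time of the Chung--Diaconis--Graham process up to a bounded error}
\author{Claude}
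\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the chain $X_{n+1}=aX_n+b_n$ on $\Z/q\Z$, where $a\ge2$ is fixed and the steps $b_n$ are i.i.d.\ with a fixed finitely supported law. Eberhard and Varj\'u showed that for almost all $q$ it mixes in $(1+o(1))H^{-1}\log q$ steps, provided that the entropy rate $H$ exceeds $\frac12\log a$.

We remove this hypothesis and determine the mixing time up to an additive constant. For almost all $q$ coprime to $a$, and for almost all primes, the time needed to come within $\eps$ of uniform is $H^{-1}\log q+c(\eps)\sqrt{\log q}+O_\eps(1)$, where $c(\eps)$ is a multiple of a Gaussian quantile. We also estimate the number of exceptional moduli.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $a\ge2$ and a finitely supported probability measure $\mu$ on $\Z$ with $\gcd(\supp\mu-\supp\mu)=1$. Starting from $X_0=0$, put
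\[
X_{n+1}=aX_n+b_n,
\]
with independent steps $b_n$ of law $\mu$, and write $\mu_n$ for the law of $X_n$. If $q$ is coprime to $a$, then $\mu_n\bmod q$ tends to the uniform measure $u_q$. We study the distance and the mixing time
\[
d_q(n)=\tfrac12\|\mu_n\bmod q-u_q\|,\qquad T_\eps(q)=\min\{n:d_q(n)\le\eps\},
\]
where $\|\cdot\|$ is the $l^1$ norm and $0<\eps<1$.

Both are governed by the \emph{information} $Z_n=-\log\mu_n(X_n)$. Set
\[
H=\lim_{n\to\infty}\frac{\E Z_n}{n},\qquad \sigma^2=\lim_{n\to\infty}\frac{\Var Z_n}{n}.
\]
The first limit is the entropy rate, which lies in $(0,\log a]$. The second is shown to exist in Section~\ref{sc:info}. The following results are known.
\begin{itemize}
\item In the original case $a=2$, $\mu=u_{\{-1,0,1\}}$, about $1.02\log_2q$ steps suffice for almost all odd $q$ (Chung--Diaconis--Graham~\cite{CDG}), and $1.004\log_2q$ steps do not (Hildebrand~\cite{Hil09}).
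\item The bound $T_\eps(q)\ll_\eps\log q\log\log q$ always holds \cite{CDG,Hil93}.
\item If $H>\frac12\log a$, then $T_\eps(q)\sim H^{-1}\log q$ for almost all $q$ and almost all primes (Eberhard--Varj\'u~\cite[Theorem~1.1]{EV}). For general $H$ they obtain an upper bound twice as large, for almost all primes in a logarithmic sense \cite[Theorem~1.2]{EV}.
\end{itemize}
See also Konyagin~\cite{Kon} on integers with missing digits in residue classes, and Breuillard--Varj\'u~\cite{BV} on typical multipliers modulo a prime.

The hypothesis $H>\frac12\log a$ comes from the large sieve, and Eberhard and Varj\'u conjectured that it can be dropped. Our main theorem confirms this, and reduces the error from $o(\log q)$ to $O(1)$. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{main}
For every $a$ and $\mu$ there is a set $\mathcal E$ of integers, with $|\mathcal E\cap[1,Q]|\ll Q/(\log Q)^2$, such that
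\[
T_\eps(q)=\frac{\log q}{H}-\frac{\sigma\,\Phi^{-1}(\eps)}{H^{3/2}}\sqrt{\log q}+O_\eps(1)
\]
for all $\eps\in(0,1)$ and all $q\notin\mathcal E$ coprime to $a$. The lower bound holds for $q\in\mathcal E$ as well.
\end{theorem}

The set $\mathcal E$ is so small that the formula holds for almost all primes too. If $\sigma>0$, there is a cut-off with a window of order $\sqrt{\log q}$ and a Gaussian profile. If $\sigma=0$, the window is bounded.

For example, if $\mu=\frac12(\delta_0+\delta_1)$ then $Z_n=n\log2$, so for every $a$ we get $T_\eps(q)=\log_2q+O_\eps(1)$ for almost all $q$. This answers \cite[Open Problem~8.1]{EV}. For the original process, $H/\log2=0.98876\ldots$ by \cite{HHMS}, so $\mu_5(11)=8/243>e^{-5H}$. By Lemma~\ref{zero} below this forces $\sigma>0$, and the profile is Gaussian.

The upper bound is proved in four steps.
\begin{enumerate}
\item As in \cite{BV,EV}, we discard the heavy atoms and estimate an $l^2$ norm. Counting divisors, as in the larger sieve argument of \cite[Section~7]{EV}, does this for any $H$, but loses a power of $\log q$.
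\item For most $q$, every fraction $r/q$ whose reduced denominator is not small has many digit changes in base $a$. Hence a sparse \emph{random} set of steps damps each such frequency.
\item We set aside such a random set and prune only the other steps. Cauchy--Schwarz over the choice of the set separates the damping from the $l^2$ bound, and the damping beats the loss. This already removes the hypothesis on $H$.
\item Two further arguments recover the cost of the steps set aside, one for $\sigma>0$ and one for $\sigma=0$.
\end{enumerate}

For the leading term alone, the exceptional set is much smaller.

\begin{theorem}\label{exceptional}
Fix $\eps\in(0,1)$ and $\delta>0$. Call $q$ \emph{slow} if $(q,a)=1$ and $T_\eps(q)>(1+\delta)H^{-1}\log q$.
\begin{enumerate}[label=(\roman*)]
\item If $H<\log a$, there are $c,C>0$ such that for large $Q$ the number of slow $q\le Q$ lies between $Q^{1-C/\log\log Q}$ and $Q^{1-c/\log\log Q}$. At most $Q^{1-c}$ of them are prime.
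\item If $H=\log a$, then $T_\eps(q)=\log_aq+O_\eps(1)$ for every $q$ coprime to $a$.
\end{enumerate}
\end{theorem}

\subsection{Notation}
Moduli are always coprime to $a$. The positive constants $c,C$ may change from line to line. They, and all implied constants, may depend on $a$ and $\mu$. We write $\nu(x)=\nu(\{x\})$, and $D$ for the diameter of $\supp\mu$. Thus $\supp\mu_n$ meets each class modulo $a^n$ at most $D$ times.

Only the law of $X_n$ matters, so from now on $(b_i)_{i\in\Z}$ is i.i.d.\ with law $\mu$ and $X_n=\sum_{0\le i<n}b_ia^i$. This shows that $d_q(n)$ is non-increasing in $n$. With $e(x)=e^{2\pi ix}$ and $\wh\nu(\xi)=\sum_x\nu(x)e(-\xi x)$, put
\[
g=|\wh\mu|^2,\qquad G_n(\xi)=\prod_{i=0}^{n-1}g(a^i\xi),\qquad A_n(\xi)=\sum_{i=0}^{n-1}\big(1-g(a^i\xi)\big).
\]
Then $|\wh{\mu_n}|^2=G_n\le e^{-A_n}$, and $g(\xi)<1$ for $\xi\ne0$ in $\R/\Z$. For a positive measure $\nu$ let
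\[
V_q(\nu)=\sum_{r=1}^{q-1}|\wh\nu(r/q)|^2=q\|\nu\bmod q\|_2^2-\|\nu\|^2.
\]

\subsection{Organization of the paper}
Section~\ref{sc:info} describes the law of $Z_n$, and Section~\ref{sc:lower} deduces the lower bound. Section~\ref{sc:fractions} contains the arithmetic estimates. Section~\ref{sc:pruning} removes the entropy hypothesis. Sections~\ref{sc:positive} and~\ref{sc:zero} prove the upper bound in Theorem~\ref{main} when $H<\log a$. Section~\ref{sc:max} treats $H=\log a$ and constructs slow moduli. Section~\ref{sc:OP} lists some remaining questions.

\section{Berry--Esseen via marker words}\label{sc:info}

We need a second-order form of the Shannon--McMillan--Breiman theorem.

\begin{theorem}\label{BE}
There is $\sigma\ge0$ such that $\E Z_n=Hn+O(1)$ and $(\Var Z_n)^{1/2}=\sigma\sqrt n+O(1)$. If $\sigma>0$, then uniformly in $z$
\[
\P(Z_n\le z)=\Phi\Big(\frac{z-Hn}{\sigma\sqrt n}\Big)+O(n^{-1/2}).
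\]
\end{theorem}

For a word $w=w_0\cdots w_{\ell-1}$ over $\supp\mu$, of length $|w|=\ell$, let
\[
X(w)=\sum_i w_ia^i,\qquad Z(w)=-\log\mu_\ell(X(w)).
\]
Then $0\le Z(w)\le C|w|$ and $Z(vw)\le Z(v)+Z(w)$. The next lemma combines a maximality argument familiar from the weak separation condition (see \cite{FL}) with the contraction argument used for hidden Markov chains in \cite{Kai}.

\begin{lemma}\label{marker}
There is a nonempty word $\omega$ such that, if $w$ contains $N\ge1$ disjoint copies of $\omega$, then for all words $v,v'$
\[
|Z(vwv')-Z(wv')-Z(vw)+Z(w)|\ll e^{-cN}.
\]
In particular,
\begin{equation}\label{cut}
Z(v\omega v')=Z(v\omega)+Z(\omega v')+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Define matrices indexed by the integers in $[-D,D]$ by
\[
M_w(x,y)=\mu_{|w|}\big(X(w)-x+a^{|w|}y\big).
\]
For $|x|\le D$ the right side vanishes unless $|y|\le D$. It follows that $M_{vw}=M_vM_w$. Also $M_w(0,0)=e^{-Z(w)}>0$. Let
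\[
\Col(w)=\{x:M_w(x,0)>0\},\qquad \Row(w)=\{y:M_w(0,y)>0\},
\]
so that $\Col(wv)\supset\Col(w)$ and $\Row(vw)\supset\Row(w)$. Choose nonempty words $\omega_1,\omega_2$ for which $S_1=\Col(\omega_1)$ and $S_2=\Row(\omega_2)$ have the largest possible sizes, and put $\omega=\omega_1\omega_2$. Then $M_\omega$ is positive on $S_1\times S_2$, a set which contains $(0,0)$. Let $P$ equal $M_\omega$ on this set and $0$ elsewhere.

If $M_v(0,x)M_\omega(x,y)M_{v'}(y,0)>0$, then $x\in\Col(\omega v')=S_1$ and $y\in\Row(v\omega)=S_2$. So the $(0,0)$ entry of a product of our matrices does not change when factors $M_\omega$ are replaced by $P$. In all four terms of the lemma we may therefore replace $M_w$ by
\[
M=B_0PB_1\cdots PB_N,
\]
where the $B_i$ are nonnegative and $B_i(0,0)>0$.

The Hilbert distance between nonnegative row vectors $f,f'$ with the same support is $\log\max(f/f')-\log\min(f/f')$. Multiplication by a nonnegative matrix does not increase it. By Birkhoff's theorem \cite{Bir}, a fixed matrix with positive entries contracts it by a factor less than $1$. We apply this to the finitely many submatrices of $P$ with rows in $S_1$ and column set $S_2$.

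Let $f$ be row $0$ of $M_v$ and $f'$ row $0$ of the identity. The vectors $fB_0P$ and $f'B_0P$ have support $S_2$ and are at distance $O(1)$. Hence $fM$ and $f'M$ are at distance $O(e^{-cN})$. Finally, $e^{Z(w)-Z(vw)}$ and $e^{Z(wv')-Z(vwv')}$ are both weighted averages of the ratios $(fM)(y)/(f'M)(y)$.
\end{proof}

We use the following theorem of Jirak \cite[Theorem~2.2]{Jir}. Let $\phi_i=F(b_i,b_{i-1},\dots)\in L^3$, and let $\phi_i'$ be obtained by replacing $b_0$ with an independent copy. Suppose that $\sum_{i\ge1}i^2\|\phi_i-\phi_i'\|_{L^3}<\infty$ and $\sum_{i\in\Z}\Cov(\phi_0,\phi_i)>0$. Then the distribution function of $\phi_0+\dots+\phi_{n-1}$, normalized to have mean $0$ and variance $1$, is $\Phi+O(n^{-1/2})$.

\begin{proof}[Proof of Theorem~\ref{BE}]
Write $Z[i,j)=Z(b_i\cdots b_{j-1})$ and
\[
\phi_i^{(\ell)}=Z[i-\ell,i+1)-Z[i-\ell,i)=O(\ell+1).
\]
A random word of length $\ell$ contains $c\ell$ disjoint copies of $\omega$ with probability $1-O(e^{-c\ell})$. So Lemma~\ref{marker} gives $\|\phi_i^{(\ell+1)}-\phi_i^{(\ell)}\|_{L^3}\ll e^{-c\ell}$. Thus $\phi_i^{(\ell)}$ converges almost surely to some $\phi_i$, and
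\begin{equation}\label{local}
\|\phi_i-\phi_i^{(\ell)}\|_{L^3}\ll e^{-c\ell}.
\end{equation}
Let $U_n=\sum_{0\le i<n}\phi_i$. As $Z_n=\sum_{0\le i<n}\phi_i^{(i)}$, we have $\|Z_n-U_n\|_{L^3}\ll1$. By \eqref{local} the covariances of the stationary sequence $(\phi_i)$ decay exponentially, so $\Var U_n=\sigma^2n+O(1)$ with $\sigma^2=\sum_i\Cov(\phi_0,\phi_i)$. This proves the first sentence of the theorem.

Let $\sigma>0$. By \eqref{local}, Jirak's theorem gives the claimed estimate for $U_n$. To transfer it, let $\tau,\tau'\ge|\omega|$ be minimal such that $b_0\cdots b_{\tau-1}$ ends with $\omega$ and $b_{-\tau'}\cdots b_{-1}$ begins with $\omega$. Both have exponential tails. If $\tau\le n$, put $Y=Z(\omega b_\tau\cdots b_{n-1})$. Since $U_n=\lim_{j\to-\infty}(Z[j,n)-Z[j,0))$, we get from \eqref{cut}
\begin{align*}
Z_n&=Y+O(\tau),\\
U_n&=Z[-\tau',n)-Z[-\tau',0)+O(1)=Y+O(\tau+\tau').
\end{align*}
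Given $\tau$ and $\tau'$, the variable $Y$ has the law of $Y_{n-\tau}$, where $Y_k=Z(\omega b_0\cdots b_{k-1})$. The event $\tau=\tau'=|\omega|$ has a fixed positive probability. Conditioning on it, and using the estimate for $U_{k+|\omega|}$, we find that $\P(|Y_k-z|\le1)\ll k^{-1/2}$ uniformly in $z$. Therefore $|\P(Z_n\le z)-\P(U_n\le z)|$ is at most
\[
\P(\tau>n/2)+\P\big(\tau\le n/2,\ |Y-z|\le C(\tau+\tau')\big)\ll n^{-1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{zero}
We have $\sigma=0$ if and only if $\|\mu_n\|_\infty\le e^{-Hn}$ for all $n$. This is the case if $H=\log a$.
\end{lemma}

\begin{proof}
If $\sigma>0$, then $\P(Z_n<Hn)$ and $\P(Z_n>Hn+\log n)$ both tend to $1/2$. The first fact rules out the bound on $\|\mu_n\|_\infty$. The second rules out $H=\log a$, because $\E e^{Z_n}=|\supp\mu_n|\le Da^n$.

Conversely, suppose $Z(w)<H|w|$ for some $w$. Passing to a power of $w$, we can make $H|w|-Z(w)$ as large as we like. Cut $b_0\cdots b_{n-1}$, with $n=k|w|$, into $k$ blocks. Let $E_j$ be the event that the $j$th block is $w$, and let $p=\P(E_j)$. Subadditivity of $Z$ and Theorem~\ref{BE} give
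\[
\E[Z_n\mid E_j]\le H(n-|w|)+Z(w)+O(1)\le\E Z_n-1.
\]
So $\Cov(Z_n,\sum_j1_{E_j})\le-kp$, while $\Var\sum_j1_{E_j}\le kp$. By Cauchy--Schwarz $\Var Z_n\ge kp$, whence $\sigma>0$.
\end{proof}

\section{The lower bound}\label{sc:lower}

Let $n_\eps(q)$ be the sum of the two main terms in Theorem~\ref{main}. The function $y\mapsto(y-1/q)_+$ is superadditive on $[0,\infty)$, so for every $q$
\[
d_q(n)\ge\alpha_n(q):=\sum_x(\mu_n(x)-1/q)_+=\E(1-e^{Z_n}/q)_+.
\]

If $\sigma=0$, then $Z_n-Hn$ is bounded in $L^2$. Hence $\alpha_n(q)>\eps$ once $\log q-Hn$ exceeds a constant depending on $\eps$.

If $\sigma>0$, Theorem~\ref{BE} shows that $Z_n$ lies in any given unit interval with probability $O(n^{-1/2})$. Consequently
\begin{equation}\label{anti}
\E e^{-|Z_n-z|}\ll n^{-1/2}\qquad(z\in\R),
\end{equation}
and $\alpha_n(q)=\Phi((\log q-Hn)/(\sigma\sqrt n))+O(n^{-1/2})$. Now let $n=n_\eps(q)+y$, with $q$ large and $|y|\le(\log q)^{1/4}$. Then $\sqrt n=(H^{-1}\log q)^{1/2}+O_\eps(1)$, and Taylor expansion at $\Phi^{-1}(\eps)$ gives
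\begin{equation}\label{taylor}
\alpha_n(Q)=\eps-\frac{c_\eps y+O_\eps(1)}{\sqrt n}\qquad(q\le Q\le2q)
\end{equation}
with $c_\eps>0$. This exceeds $\eps$ when $-y$ is a large enough constant.

In both cases $T_\eps(q)\ge n_\eps(q)-O_\eps(1)$.

\section{Fractions and divisors}\label{sc:fractions}

In Sections~\ref{sc:fractions}--\ref{sc:zero} we assume $H<\log a$, and we fix $\rho\in(1,2)$ with $\rho<H^{-1}\log a$.

Let $\cF_m$ be the set of nonzero fractions in $\R/\Z$ whose reduced denominator is coprime to $a$ and at most $a^m$. Multiplication by $a$ permutes $\cF_m$. The digit counting in the next lemma goes back to \cite{CDG}; compare \cite[Lemma~4.1]{EV}.

\begin{lemma}\label{small}
For $\beta>0$ and $1\le m\le\ell\le2m$,
\begin{equation}\label{count}
\sum_{\xi\in\cF_m}e^{-\beta A_\ell(\xi)}\le a^{2m-\ell+1}\big((1+ae^{-c\beta})^\ell-1\big).
\end{equation}
For $t>0$ and $n\ge2m$,
\begin{equation}\label{holder}
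\sum_{\xi\in\cF_m}e^{-tA_n(\xi)}\le a\big(\exp(2am\,e^{-ctn/m})-1\big).
\end{equation}
\end{lemma}

\begin{proof}
Expand $\xi=0.\xi_1\xi_2\ldots$ in base $a$. Call $i\in\{1,\dots,\ell\}$ \emph{active} unless $\xi_i=\xi_{i+1}\in\{0,a-1\}$. If $i$ is active, then $a^{i-1}\xi$ is at distance at least $a^{-2}$ from $\Z$, so it contributes at least $c$ to $A_\ell(\xi)$. A string $\xi_1\cdots\xi_{\ell+1}$ is determined by $\xi_1$, the active indices, and the digits that follow them. So at most $\binom\ell ja^{j+1}$ strings have $j$ active indices.

The points of $\cF_m$ are $a^{-2m}$-separated, so each string arises at most $a^{2m-\ell}$ times. They are at distance at least $a^{-m}$ from $0$, so $j=0$ does not occur. Summing over $j\ge1$ gives \eqref{count}.

For \eqref{holder}, let $k=\lfloor n/2m\rfloor\ge n/4m$. We have $A_n(\xi)\ge\sum_{j<k}A_{2m}(a^{2mj}\xi)$. By H\"older's inequality the sum is at most $\sum_{\cF_m}e^{-tkA_{2m}}$, and \eqref{count} applies.
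\end{proof}

\begin{lemma}\label{bad}
There is $\kappa>0$ with the following property. Call a modulus $s>1$ \emph{bad} if $A_n(r/s)<\kappa n$ for some $r$ coprime to $s$ and some $n\ge\rho\log_as$. Then there are $O(Q^{1-c})$ bad $s\le Q$, and $O(Qe^{-cm})$ integers $q\le Q$ have a bad divisor greater than $a^m$.
\end{lemma}

\begin{proof}
Let $m$ be large and $\ell=\lfloor\rho(m-1)\rfloor\in[m,2m]$. Choose $\beta$, and then $\kappa$, so that $1+ae^{-c\beta}$ and $e^{2\beta\kappa}$ are at most $a^{(\rho-1)/8}$. By \eqref{count}, the number of $\xi\in\cF_m$ with $A_\ell(\xi)<2\kappa\ell$ is
\[
\ll a^{(2-\rho)m+(\rho-1)\ell/4}\le a^{m-(\rho-1)m/2}.
\]
Suppose $s\in(a^{m-1},a^m]$ is not the denominator of such a $\xi$. Then $A_n(r/s)\ge2\kappa\ell\lfloor n/\ell\rfloor\ge\kappa n$ for all $n\ge\ell$ and $(r,s)=1$, so $s$ is not bad. Summing over $m$ gives the first claim. The second follows by summing $Q/s$ over bad $s>a^m$.
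\end{proof}

For $0\le t\le1/2$ let $W_t=\sum_{0\le i<n}c_ia^i$, where the $c_i$ are independent, and $c_i$ is $0$ with probability $t$ and a copy of $b_0-b_1$ otherwise. For $x\neq0$ let $\tau_a(x)$ be the number of positive divisors of $x$ coprime to $a$, and put $\tau_a(0)=0$.

\begin{lemma}\label{divisors}
There is a constant $B$ such that $\E\,\tau_a(W_t)^2\ll n^B$ for all $n\ge1$ and $0\le t\le1/2$.
\end{lemma}

\begin{proof}
We may take $n$ large. By \eqref{holder}, there is $c_1>0$ such that
\begin{equation}\label{level}
\sum_{\xi\in\cF_m}e^{-A_n(\xi)/2}\ll a^{m/2}\qquad(m\le c_1n).
\end{equation}
Put $y=a^{\lfloor c_1n\rfloor}$. We pass to divisors of size at most $y$ by Landreau's method \cite{Lan}. If $0<|x|\le Da^n$, write the largest divisor of $x$ coprime to $a$ as a product of as few factors as possible, each of them prime or at most $y$. Any two factors have product greater than $y$, so their number is at most a constant $k$. As $\tau_a$ is submultiplicative,
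\[
\tau_a(x)^2\ll\sum_{d\mid x,\ d\le y,\ (d,a)=1}\tau_a(d)^{2k}.
\]
Next, $0\le\E e(\xi W_t)\le e^{-A_n(\xi)/2}$, so $\P(d\mid W_t)\le d^{-1}\sum_{r\bmod d}e^{-A_n(r/d)/2}$. Group the fractions by their reduced denominator $s$, and write $d=sd'$. This gives
\[
\E\,\tau_a(W_t)^2\ll\sum_{d'\le y}\frac{\tau_a(d')^{2k}}{d'}\sum_{\substack{s\le y\\(s,a)=1}}\frac{\tau_a(s)^{2k}}{s}\sum_{\substack{r\bmod s\\(r,s)=1}}e^{-A_n(r/s)/2}.
\]
The sum over $d'$ is $n^{O(1)}$. The rest is $O(1)$, by \eqref{level} and the bound $\tau_a(s)^{2k}\ll s^{1/4}$.
\end{proof}

\section{The random pruning argument}\label{sc:pruning}

Let $Q$ be large, $n\ge\rho\log_aQ$, and $n^{-9/10}\le t\le1/2$. For $I\subset\{0,\dots,n-1\}$, let $\mu_I$ be the law of $X_I=\sum_{i\in I}b_ia^i$, so that $\mu_n=\mu_I*\mu_{I^c}$. Now choose $I$ at random, independently of the steps, by including each index independently with probability $t$. Put
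\[
Z^*=-\log\mu_{I^c}(X_{I^c}).
\]
We have $Z_n\le Z^*+C|I|$ and $\P(|I|>3tn)\le e^{-tn}$. In the other direction,
\[
\E[e^{Z^*-Z_n}\mid I]=\sum_x\mu_I(x)\sum_{y\in\supp\mu_{I^c}}\mu_n(x+y)\le1.
\]
Therefore
\begin{equation}\label{close}
\P(|Z^*-Z_n|>Ctn)\le2e^{-tn}.
\end{equation}

For $\Lambda\subset[\log Q,\infty)$ define
\[
\nu_\Lambda(x)=\P(X_n=x,\ Z^*\in\Lambda).
\]
Equivalently $\nu_\Lambda=\E[\mu_I*\lambda_I]$, where $\lambda_I$ is the restriction of $\mu_{I^c}$ to $\{y:-\log\mu_{I^c}(y)\in\Lambda\}$. Since $\lambda_I\le1/Q$ pointwise, we have $\nu_\Lambda\le\min(\mu_n,1/Q)$.

\begin{proposition}\label{pruning}
We have $V_q(\nu_\Lambda)\ll1/n$ for all such $\Lambda$ and all moduli $q\le Q$ outside a set of size $O(Qe^{-ctn/\log n})$. This set contains $O(Q^{1-c}+Qe^{-ctn})$ primes.
\end{proposition}

\begin{proof}
By independence,
\[
\E|\wh{\mu_I}(\xi)|^2=\prod_{i<n}\big(1-t+tg(a^i\xi)\big)\le e^{-tA_n(\xi)}.
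\]
So Cauchy--Schwarz in $I$ gives
\begin{equation}\label{CS}
|\wh{\nu_\Lambda}(\xi)|^2\le e^{-tA_n(\xi)}\,\E|\wh{\lambda_I}(\xi)|^2.
\end{equation}
Let $m=\lfloor c_2tn/\log n\rfloor$ with $c_2$ small. By \eqref{CS} and \eqref{holder}, the frequencies in $\cF_m$ contribute $O(1/n)$ to $V_q(\nu_\Lambda)$.

Discard the $q$ with a bad divisor greater than $a^m$. For the other $q$, all remaining frequencies have $A_n(r/q)\ge\kappa n$. Moreover,
\[
\E\sum_{r\bmod q}|\wh{\lambda_I}(r/q)|^2=q\,\E\sum_{x\equiv y\ (q)}\lambda_I(x)\lambda_I(y)\le1+R_q,
\]
where $R_q=q\,\P(q\mid W_t,\ W_t\ne0)$. Here we used $\lambda_I\le1/Q$ for $x=y$, and $\lambda_I\le\mu_{I^c}$ for $x\ne y$. By \eqref{CS}, the remaining frequencies contribute at most $e^{-\kappa tn}(1+R_q)$.

Lemma~\ref{divisors} gives $\sum_{q\le Q}R_q\le Q\,\E\tau_a(W_t)\ll Qn^B$. So $R_q\le e^{\kappa tn/2}$ with $O(Qe^{-ctn})$ exceptions. The moduli discarded earlier are counted by Lemma~\ref{bad}.
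\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{exceptional}(i)]
Take $\Lambda=[\log Q,\infty)$ and $n=\lfloor(1+\delta)H^{-1}\log(Q/2)\rfloor$, and let $t$ be a small constant depending on $\delta$. Since $Z_n/n\to H$ in probability, \eqref{close} gives $\|\nu_\Lambda\|=1-o(1)$. For $q\in(Q/2,Q]$ outside the exceptional set of Proposition~\ref{pruning},
\[
d_q(n)\le1-\|\nu_\Lambda\|+V_q(\nu_\Lambda)^{1/2}=o(1),
\]
so $q$ is not slow. Now sum over dyadic ranges.
\end{proof}

For the next two sections, $Q$ is a large power of $2$ and
\[
\rho\log_aQ\le n\le2H^{-1}\log Q.
\]
By the choice of $\rho$, this range contains $n_\eps(q)+O_\eps(1)$ for large $q\in(Q/2,Q]$. \emph{Most $q$} will mean all moduli $q\in(Q/2,Q]$ with $O(Q/n^3)$ exceptions. The union of these exceptions over $n$ and $Q$ is the set $\mathcal E$ of Theorem~\ref{main}.

\section{The case of positive variance}\label{sc:positive}

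Assume $\sigma>0$, and put
\[
z=\log Q,\qquad t=n^{-9/10},\qquad K=\lceil n^{1/5}\rceil.
\]
Random pruning loses some atoms whose information is just above $z$. To restore them, we show that they rarely collide modulo $q$.

Let $(b',I')$ be an independent copy of $(b,I)$, and mark the associated variables with primes. For an event $E$ put
\[
C_q(E)=q\,\P\big(E\cap\{X_n\equiv X_n'\bmod q,\ X_n\ne X_n'\}\big).
\]
By Cauchy--Schwarz and Lemma~\ref{divisors},
\[
\sum_{q\le Q}C_q(E)\le Q\,\E[1_E\,\tau_a(X_n-X_n')]\ll Qn^{B/2}\,\P(E)^{1/2}.
\]
Call $E$ \emph{negligible} if $\P(E)\ll\exp(-n^c)$. In that case $C_q(E)\le1/n$ for most $q$.

\begin{lemma}\label{swap}
Let $E_0$ be the event that $Z_n$ and $Z_n'$ both lie in $[z-K/2,z+K/2]$. Then $C_q(E_0)\ll K^2/n$ for most $q$.
\end{lemma}

\begin{proof}
We will raise $Z_n$ and $Z_n'$ without changing $X_n-X_n'$.

A long random word has the form $\omega v\omega$ with a fixed positive probability. By Theorem~\ref{BE}, there are therefore two words $w^0,w^1$ of this form, of the same length $\ell$, with $Z(w^1)-Z(w^0)$ as large a constant as we please. Two applications of \eqref{cut} give
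\[
Z(vw^jv')=Z(v\omega)+Z(w^j)+Z(\omega v')+O(1),
\]
with an error independent of $\ell$. So we can fix $w^0,w^1$ such that replacing $w^0$ by $w^1$ inside any word raises $Z$ by an amount in $[1,C]$.

Cut $\{0,\dots,n-1\}$ into $k=\lfloor n/\ell\rfloor$ blocks of length $\ell$ and a remainder. A block has \emph{type $j$} if both $b$ and $b'$ read $w^j$ on it. Let $p_j$ be the probability of this, and $N_j$ the number of such blocks. Call $(b,b')$ \emph{balanced} if $|N_j-p_jk|\le n^{2/3}$ for $j=0,1$. By Hoeffding's inequality, being unbalanced is negligible.

Given a balanced pair, choose $K$ blocks of type $0$ uniformly at random and change them to type $1$. Consider a possible outcome, with $N_0-K$ and $N_1+K$ blocks of the two types. The probability that the pair is balanced and produces this outcome is its probability under the law of $(b,b')$ multiplied by
\[
\binom{N_1+K}{K}\binom{N_0}{K}^{-1}\Big(\frac{p_0}{p_1}\Big)^K=\big(1+O(n^{-1/3})\big)^K\le2.
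\]
The change preserves $X_n-X_n'$. It takes $E_0$ into the event $E_1$ that $Z_n,Z_n'\in[z+K/2,z+C_1K]$, for a constant $C_1$. Hence $C_q(E_0)\le2C_q(E_1)+1/n$ for most $q$.

Let $\Lambda=[z,z+2C_1K]$, and note that $tn=o(K)$. By \eqref{close}, outside a negligible event $E_1$ implies that $Z^*$ and its copy lie in $\Lambda$. By \eqref{close} and Theorem~\ref{BE}, $\|\nu_\Lambda\|\ll K/\sqrt n$. So Proposition~\ref{pruning} gives, for most $q$,
\[
C_q(E_1)\le q\|\nu_\Lambda\bmod q\|_2^2+\frac1n=\|\nu_\Lambda\|^2+V_q(\nu_\Lambda)+\frac1n\ll\frac{K^2}{n}.\qedhere
\]
\end{proof}

\begin{proposition}\label{truncation}
Let $\pi=\min(\mu_n,1/Q)$. Then $V_q(\pi)\ll n^{-1/2}$ for most $q$.
\end{proposition}

\begin{proof}
Write $\pi=\nu+\eta$ with $\nu=\nu_{[z,\infty)}$, so that $0\le\eta\le\pi$. By Proposition~\ref{pruning}, it is enough to prove that
\begin{equation}\label{eta}
q\sum_{x\equiv x'\ (q)}\eta(x)\eta(x')\ll n^{-1/2}.
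\end{equation}
The terms $x=x'$ contribute at most $Q\|\pi\|_2^2=\E e^{-|Z_n-z|}$, which is $O(n^{-1/2})$ by \eqref{anti}.

Let $S=\{x:|\log\mu_n(x)+z|\le K/2\}$. The terms with distinct $x,x'\in S$ contribute at most $C_q(E_0)\ll n^{-3/5}$. On atoms heavier than those of $S$ we have $\eta\le e^{-K/2}\mu_n$. The atoms lighter than those of $S$ have total $\eta$-mass at most $\P(Z_n>z+K/2,\ Z^*<z)$, and \eqref{close} applies. Thus the remaining terms come from a measure that is dominated by $\mu_n\otimes\mu_n$ and has mass $O(\exp(-n^c))$. On an enlarged probability space this is the law of $(X_n,X_n')$ restricted to a negligible event. So it contributes at most $1/n$ to \eqref{eta} for most $q$.
\end{proof}

We can now prove the upper bound in Theorem~\ref{main} for $\sigma>0$. Let $n=n_\eps(q)+y$ with $y$ bounded, and let $\alpha=\alpha_n(Q)=1-\|\pi\|$, which is close to $\eps$. Under $u_q$, the function $f=q(\pi\bmod q)$ has mean $1-\alpha$ and variance $V_q(\pi)$. Since $(x-\alpha)_+\le x^2/(4\alpha)$, for most $q$ we have
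\[
d_q(n)\le\alpha+\int(f-1)_+\,du_q\le\alpha+\frac{V_q(\pi)}{4\alpha}\le\eps-\frac{c_\eps y-O_\eps(1)}{\sqrt n},
\]
by \eqref{taylor} and Proposition~\ref{truncation}. This is at most $\eps$ when $y$ is a large enough constant.

\section{The case of zero variance}\label{sc:zero}

Assume $\sigma=0$ and $H<\log a$. By Lemma~\ref{zero} there are no heavy atoms to remove. Since $4d_q(n)^2\le V_q(\mu_n)$, the upper bound in Theorem~\ref{main} follows from the next estimate.

\begin{proposition}
For most $q$ we have $V_q(\mu_n)\ll qe^{-Hn}+1/n$.
\end{proposition}

\begin{proof}
We majorize $G_n$, at the relevant frequencies, by a function whose Fourier coefficients are small in $l^1$. Fix an integer $j\ge B+8$, and set
\[
F(\xi)=\binom nj^{-1}\sum_{|I|=j}\ \prod_{i\in I}\big(1-g(a^i\xi)\big)\prod_{i\notin I}g(a^i\xi)\ge0,
\]
where $I$ runs over subsets of $\{0,\dots,n-1\}$. If numbers $x_i\in[0,1]$ have sum $A\ge j$, then $j!\sum_{|I|=j}\prod_{i\in I}x_i\ge(A-j)^j$, as one sees by choosing the indices one at a time. Hence $F(\xi)\ge(\kappa/2)^jG_n(\xi)$ whenever $A_n(\xi)\ge\kappa n$.

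Let $m=\lfloor c_2n/\log n\rfloor$. By \eqref{holder}, $\sum_{\cF_m}G_n\ll1/n$. By Lemma~\ref{bad}, most $q$ have no bad divisor greater than $a^m$. For these $q$,
\[
V_q(\mu_n)\ll\frac1n+\sum_{r\bmod q}F(r/q).
\]

Let $W_0=\sum c_ia^i$ be as in Lemma~\ref{divisors}, and put
\[
\theta_i=\frac{1_{c_i=0}}{\P(c_i=0)}-1,\qquad\Theta=\binom nj^{-1}\sum_{|I|=j}\prod_{i\in I}\theta_i.
\]
Since $\E[\theta_ie(\xi c_i)]=1-g(\xi)$, we have $F(\xi)=\E[\Theta\,e(\xi W_0)]$. Therefore
\[
\sum_{r\bmod q}F(r/q)=q\int_0^1F+q\,\E[\Theta\,1_{q\mid W_0,\ W_0\ne0}].
\]
For the first term, Lemma~\ref{zero} gives
\[
\int_0^1F\le\max_{|I|=j}\|\mu_{I^c}\|_2^2\le\|\mu\|_\infty^{-j}\|\mu_n\|_\infty\ll e^{-Hn}.
\]
The $\theta_i$ are independent with mean zero, so $\E\Theta^2\ll n^{-j}$. The absolute values of the second term therefore sum over $q\le Q$ to at most
\[
Q\,\E[|\Theta|\,\tau_a(W_0)]\ll Qn^{(B-j)/2}\le Qn^{-4}.
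\]
So this term is at most $1/n$ for most $q$.
\end{proof}

\section{Maximal entropy and slow moduli}\label{sc:max}

The two cases of Theorem~\ref{exceptional} are distinguished by the zeros of $g$. The next two lemmas adapt standard arguments from the theory of refinement equations; see Protasov~\cite{Pro} and Conze--Raugi~\cite{CR}.

\begin{lemma}\label{zeros}
The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $H=\log a$.
\item $\prod_{i\ge1}g(r/a^i)=0$ for every integer $r$ not divisible by $a$.
\item There is $J$ such that $G_n(\xi)=0$ whenever $a^n\xi=0\ne a^J\xi$ in $\R/\Z$.
\end{enumerate}
They imply that $\Sigma_n:=\sum_{a^n\xi=0}G_n(\xi)\le D$ for all $n$.
\end{lemma}

\begin{proof}
We have $\Sigma_n=a^n\|\mu_n\bmod a^n\|_2^2$. Define the \emph{level} of $\xi$ to be the least $j\ge0$ with $a^j\xi=0$. The points of level $j\ge1$ are the $r/a^j$ with $a\nmid r$, and $G_n(r/a^j)=\prod_{i=1}^jg(r/a^i)$ for $j\le n$.

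Under (a), Lemma~\ref{zero} gives $\Sigma_n\le D$. The points $r/a,\dots,r/a^n$ contribute at least $n\prod_{i\ge1}g(r/a^i)$ to $\Sigma_n$, so (b) follows.

Under (b), some factor $g(r/a^i)$ vanishes, because $\sum_i(1-g(r/a^i))<\infty$. As $g$ has finitely many zeros, the level $i$ is bounded independently of $r$. This gives (c).

Under (c), $a^n\|\mu_n\|_2^2\le\Sigma_n\le a^J$. Since $\E Z_n\ge-\log\|\mu_n\|_2^2$, we get (a).
\end{proof}

\begin{lemma}\label{shift}
If $H=\log a$, then $\|\mu_n-\delta_{a^J}*\mu_n\|\ll e^{-cn}$.
\end{lemma}

\begin{proof}
The positive operator $\cL f(\xi)=\sum_{a\zeta=\xi}g(\zeta)f(\zeta)$ preserves the trigonometric polynomials of degree at most $\max(D,a^J)$. The function $\cL^n1$ has nonnegative Fourier coefficients, so $\cL^n1\le\cL^n1(0)=\Sigma_n\le D$. Thus the powers of $\cL$ are bounded, and their Ces\`aro means converge on this space.

Let $f(\xi)=|1-e(a^J\xi)|^2$, and let $h,h_1$ be the Ces\`aro limits of $\cL^nf$ and $\cL^n1$. They are fixed by $\cL$, with $0\le h\le4h_1$ and $h_1(0)\ge1$. By Lemma~\ref{zeros}(c), $h(0)=0$. We claim that $h=0$.

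The functions $\psi=h/h_1$ and $p(\zeta)=g(\zeta)h_1(\zeta)/h_1(a\zeta)$ are bounded quotients of trigonometric polynomials, so they extend analytically to $\R/\Z$. They satisfy
\[
\sum_{a\zeta=\xi}p(\zeta)=1,\qquad\sum_{a\zeta=\xi}p(\zeta)\psi(\zeta)=\psi(\xi).
\]
If $h\ne0$, the set $S$ on which $\psi$ is maximal is finite and avoids $0$. The sets $\{\zeta:a\zeta=\xi,\ p(\zeta)>0\}$, for $\xi\in S$, are disjoint nonempty subsets of $S$. So they are singletons covering $S$. Hence multiplication by $a$ permutes $S$, and $p=1$ on $S$. Take $\xi\in S$ and $\ell\ge1$ with $a^\ell\xi=\xi$. Then
\[
1=\prod_{i<\ell}p(a^i\xi)=G_\ell(\xi)\lim_{x\to0}\frac{h_1(\xi+x)}{h_1(\xi+a^\ell x)}\le G_\ell(\xi)<1,
\]
a contradiction.

The nonnegative sequence
\[
y_n=\int_0^1\cL^nf=a^n\|\mu_n-\delta_{a^J}*\mu_n\|_2^2
\]
therefore has Ces\`aro limit $0$. As $\cL$ has bounded powers, $y_n=\sum_{|\lambda|=1}\gamma_\lambda\lambda^n+O(e^{-cn})$, where the sum is finite. Each $\gamma_\lambda$ is the Ces\`aro limit of $y_n\lambda^{-n}$, so it is $0$. Since $|\supp\mu_n|\le Da^n$, the lemma follows by Cauchy--Schwarz.
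\end{proof}

\begin{proof}[Proof of Theorem~\ref{exceptional}(ii)]
Applying Lemma~\ref{shift} to the steps $b_i,\dots,b_{n-1}$ gives $\|\mu_n-\delta_{a^{J+i}}*\mu_n\|\ll e^{-c(n-i)}$. Let $n\ge m=\lceil\log_aq\rceil$ and $0\le x<q$. Expanding $x$ in base $a$, we obtain
\[
\|\mu_n-\delta_{a^Jx}*\mu_n\|\ll e^{-c(n-m)}.
\]
The numbers $a^Jx$ run over all classes modulo $q$, so averaging over $x$ gives $d_q(n)\ll e^{-c(n-m)}$. Section~\ref{sc:lower} supplies the lower bound.
\end{proof}

As $\sigma=0$ when $H=\log a$, this also completes the proof of Theorem~\ref{main}. It remains to construct slow moduli. We use the moduli $a^k-1$ and the test function of \cite{CDG}; see also \cite{Hil93}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{exceptional}(i)]
By Lemma~\ref{zeros}, there is $r\ne0$ with $\beta=\prod_{i\ge1}g(r/a^i)>0$. For large $k$ put
\[
s=a^k-1,\qquad f(x)=\sum_{j=0}^{k-1}e(-a^jrx/s).
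\]
If $s\mid r(a^j-1)$ with $0<j<k$, then $s\mid r(a^{\gcd(j,k)}-1)$, which is impossible for large $k$. So the $k$ frequencies are distinct and nonzero. Under $u_s$, the function $f$ therefore has mean $0$ and variance $k$.

Let $n=k\ell$ with $\ell=\lfloor c_3\log k\rfloor$. We have $a^k\equiv1\bmod s$, and $G_k(r/s)\to\beta$ as $k\to\infty$. So if $c_3$ is small,
\[
|\E f(X_n)|=k\,G_k(r/s)^{\ell/2}\ge k^{9/10}.
\]
Changing one step changes $f(X_n)$ by at most $2\pi|r|D\sum_{j<k}a^j/s=O(1)$. By the Efron--Stein inequality $\Var f(X_n)\ll k\log k$. Chebyshev's inequality now gives $d_s(n)\to1$. Since $d_q(n)\ge d_s(n)$ when $s\mid q$, we have for large $k$
\begin{equation}\label{slow}
T_\eps(q)\gg k\log k\qquad\text{whenever }(a^k-1)\mid q.
\end{equation}
Take $k=\lceil C\log Q/\log\log Q\rceil$ with $C$ large in terms of $\delta$. Then every multiple $q\le Q$ of $s$ that is coprime to $a$ is slow, and there are $\gg Q/s$ of them.
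\end{proof}

\section{Open problems}\label{sc:OP}

When $\sigma=0$, we have not determined the profile inside the bounded window. In the simplest case one might expect the residues of $X_n$ to behave like independent random points.

\begin{OP}
Let $a\ge3$ and $\mu=\frac12(\delta_0+\delta_1)$, and fix $\lambda>0$. For almost all $q$ close to $2^n/\lambda$, is the number of points of $\supp\mu_n$ in a random class modulo $q$ approximately Poisson with mean $\lambda$?
\end{OP}

In \cite[Open Problem~8.3]{EV} it is asked whether every $q$ coprime to $6$ has the entropic mixing time for at least one of the multipliers $2$ and $3$. For composite $q$ the answer is no. Take $\mu=\frac13\delta_0+\frac23\delta_1$ and $q=(2^k-1)(3^k-1)/2$ with $k$ odd. By \eqref{slow}, both mixing times are $\gg\log q\log\log q$. This construction says nothing about primes.

\begin{OP}
Suppose $H<\log a$. Is the number of slow primes up to $Q$ at most $Q^{o(1)}$?
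\end{OP}

\end{document}
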